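\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\Sb{\mathbf{S}}
\def\eps{\varepsilon}
\def\pf{\noindent{\sl Proof:} }

\title{Entropy classes and the bounded cohomology of Lie groups made discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected non-solvable Lie group, for instance $SO(3)$, and let $G^\delta$ be the underlying abstract group. For every $n\geq 7$ we construct infinitely many independent classes of positive Gromov seminorm in $H^n_b(G^\delta;\RR)$, all of them trivial in ordinary cohomology. We also show that the seminorm fails to be a norm in each of these degrees. If $G$ is linear and $n$ is not divisible by $3$, our classes cannot be approximated by polynomials in Galois conjugates of continuous classes. They are obtained by applying a nonlinear cohomology operation, built from entropy, to the Fourier coefficients of the hyperbolic volume over a Galois group.
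\end{abstract}

\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

\paragraph{(0.1)} Let $G$ be a connected Lie group and $G^\delta$ the same group with the discrete topology. The cohomology of $G^\delta$ consists of the characteristic classes of flat $G$-bundles \cite{Mi}. Its bounded version $H^\bullet_b(G^\delta)$, always with real coefficients, carries the Gromov seminorm and a comparison map
\[
H^\bullet_b(G^\delta)\longrightarrow H^\bullet(G^\delta).
\]
If $G$ is solvable, then $G^\delta$ is amenable and $H^n_b(G^\delta)=0$ for $n>0$. What happens for the other Lie groups, already for the compact ones, is among the problems raised by Monod in \cite{M2}.

The standard source of classes is the following. Suppose $G\subset SL_m(\CC)$. Finitely many field automorphisms $\sigma_1,\dots,\sigma_r$ of $\CC$ give a homomorphism $G^\delta\to SL_m(\CC)^r$, along which one can pull back continuous bounded cocycles. We say that the resulting classes are {\em of finite type}. They form a subalgebra of $H^\bullet_b(G^\delta)$, which contains the Galois conjugates of the hyperbolic volume class in degree $3$ and their products.

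There are good reasons to expect this subalgebra to be everything, up to completion. For simply connected simple groups over a number field, the analogous statement holds in ordinary real cohomology, by Borel and Yang \cite{BY}. In bounded cohomology it holds for irreducible lattices in degrees less than twice the rank, by Monod \cite{M3}. Moreover, $G^\delta$ contains arithmetic lattices of arbitrarily large rank.

\paragraph{(0.2)} We show that this expectation is false, and that the bounded cohomology of $G^\delta$ is large and non-Hausdorff in all high degrees.

\begin{thmA}
Let $G$ be a connected non-solvable Lie group and $n\geq 7$.

(a) The kernel of $H^n_b(G^\delta)\to H^n(G^\delta)$ contains a subspace of dimension $2^{\aleph_0}$ on which the Gromov seminorm is a norm.

(b) There is a non-zero class in $H^n_b(G^\delta)$ of seminorm zero.
\end{thmA}

Thus, for a connected Lie group $G$ and any one degree $n\geq 7$, four properties are equivalent: $G$ is solvable; $H^n_b(G^\delta)=0$; the comparison map is injective in degree $n$; the seminorm on $H^n_b(G^\delta)$ is a norm.

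\begin{thmB}
Suppose in addition that $G\subset SL_m(\CC)$ and that $3$ does not divide $n$. Then the subspace in Theorem A(a) can be chosen so that each of its non-zero elements is at positive distance from the classes of finite type.
\end{thmB}

\paragraph{(0.3)} The closest earlier results concern low degrees. Galois conjugates of the volume have long been used to study the homology of $SO(3)^\delta$ and $SL_2(\CC)^\delta$, see \cite{DS}. Bucher and Monod \cite{BM} computed low-degree bounded cohomology of $S$-arithmetic subgroups of $SL_2$. Farre \cite{F} showed that volume classes of dense representations give large subspaces in degree $3$. Together with the rigidity of the volume, his results already lead to classes in the kernel of the comparison map in that degree. These Galois conjugates of the volume are all of finite type, and their products occupy only the degrees divisible by $3$. The first non-zero classes of seminorm zero, for free groups and surface groups, are due to Soma \cite{So}.

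\paragraph{(0.4)} Let us describe the construction. Take a family of automorphisms of $\CC$ indexed by a group $\Omega=\{\pm1\}^N$. The corresponding volumes of a $3$-simplex form a bounded function on $\Omega$, so its Fourier transform is bounded in $\ell^2$. The cup product of two such Fourier transforms is therefore a $6$-cocycle $c$ with values in $\ell^1$, bounded independently of $N$.

The entropy $E:\ell^1\to\RR$ is additive up to a bounded error, but it is not close to any linear functional. Hence $\beta c=\delta(E\circ c)$ is again bounded independently of $N$, although its obvious primitive $E\circ c$ is not. The operation $\beta$ can be iterated. Our classes are limits of its iterates as $N\to\infty$.

\paragraph{(0.5)} The proof draws on three known constructions.

The first is the entropy itself. Ribe \cite{R} and Kalton \cite{K} used it to produce a non-trivial extension of $\ell^1$ by $\RR$, and $\beta$ is the connecting map of that extension. Splicing such extensions is the idea behind the non-vanishing of $\mathrm{Ext}^2(\ell^1,\RR)$ for quasi-Banach spaces in \cite{CCCFG}.

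The second is the recursion of Shapiro and Rudin \cite{Ru}. It gives functions with only five possible values whose Fourier transforms have large entropy. From them we build the chains that detect our classes.

The third is the transfer from a lattice to the ambient Lie group, see \cite{M1}. It allows us to test a cocycle of $G^\delta$ on chains of a large power of $SL_2(\CC)$.

\paragraph{(0.6)} Our results fall short of a computation of $H_b^\bullet(G^\delta)$. In particular, we do not decide whether $H^4_b$ and $H^5_b$ of $SO(3)^\delta$ vanish. The direct analog of our construction in degree $4$ is ruled out by the theorem of Kalton and Roberts \cite{KR}, according to which $\ell^\infty$ carries nothing like the entropy.

\paragraph{(0.7)} The paper is arranged as follows.

Chapter \ref{sec:ent} is elementary. The operation $\beta$ is defined in \S\ref{sub:beta} and computed on a model complex in \S\ref{sub:RS}.

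In Chapter \ref{sec:pow} we define cocycles $A_N$ on powers of $SL_m(\CC)$. We then map the model complex to the bar complex of such a power. This gives chains with small boundary on which $A_N$ stays away from zero (Proposition \ref{prop:Z}).

In Chapter \ref{sec:disc} we pull the $A_N$ back by automorphisms of $\CC$ and restrict them to arithmetic subgroups. The outcome is Theorem \ref{thm:main}, from which Theorems A and B follow.

\section{Entropy as a cohomology operation}\label{sec:ent}

\subsection{Background on bounded cochains}

\paragraph{A. Based complexes.} A {\em based complex} is a chain complex $(C_\bullet,\partial)$ of real vector spaces with a chosen basis in each degree. Chains are given the $\ell^1$-norm. A $j$-cochain with values in a normed space $V$ is a linear map $c:C_j\to V$. We put $\delta c=c\circ\partial$ and $\|c\|=\sup_x\|c(x)\|$, the supremum being over basis elements.

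A linear map of based spaces has {\em size $\leq D$} if it takes each basis element to a combination of at most $D$ basis elements, with coefficients of absolute value $\leq D$. Its $\ell^1$-norm is then at most $D^2$.

\paragraph{B. Groups.} For a group $\Gamma$ we denote by $C_\bullet(\Gamma)$ the real bar complex. Its basis in degree $j$ is $\Gamma\backslash\Gamma^{j+1}$, and its differential in that degree has size $\leq j+1$. Cochains are left invariant functions on $\Gamma^{j+1}$. The bounded scalar cochains compute $H^\bullet_b(\Gamma)$, and the seminorm of a class is the infimum of the norms of its representatives. For a Lie group, chains always mean finite chains of the underlying abstract group.

\subsection{The operation $\beta$}\label{sub:beta}

\paragraph{A. The entropy map.} Put $\eta(t)=-t\log|t|$ and $\eta(0)=0$. For finite sets $X,Y$ define
\[
E:\ell^1(Y\times X)\longrightarrow\ell^1(Y),\qquad
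E(f)(y)=\sum_{x\in X}\eta\bigl(f(y,x)\bigr)-\eta\Bigl(\sum_{x\in X}f(y,x)\Bigr).
\]
This map is continuous, and it commutes with extension by zero to larger sets $X,Y$. When $Y$ is a point and $f$ is a probability vector, $E(f)$ is the entropy of $f$.

\begin{lem}\label{lem:E}
(a) We have $E(\lambda f)=\lambda E(f)$ for all $\lambda\in\RR$.

(b) For each $D$ there is a number $C_D$, independent of $X$ and $Y$, such that
\[
f_1+\dots+f_D=0\quad\Longrightarrow\quad \Bigl\|\sum_jE(f_j)\Bigr\|\leq C_D\sum_j\|f_j\|.
\]
\end{lem}

\pf Part (a) follows from $\eta(\lambda t)=\lambda\eta(t)+t\eta(\lambda)$. By the same identity, the continuous function $\sum_j\eta(t_j)$ is homogeneous of degree one on the hyperplane $\sum_j t_j=0$ in $\RR^D$. So it is bounded there by a multiple of $\sum_j|t_j|$. Apply this to $t_j=f_j(y,x)$ for each $(y,x)$ and to $t_j=\sum_xf_j(y,x)$ for each $y$, and add the results. \qed

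\paragraph{B. Definition and functoriality.} Let $c$ be a cochain of a based complex with values in $\ell^1(Y\times X)$. We write $Ec$ for the $\ell^1(Y)$-valued cochain which takes a {\em basis element} $x$ to $E(c(x))$. If $c$ is a cocycle, we put
\[
\beta c=\delta(Ec).
\]
Note that $\beta(\lambda c)=\lambda\beta c$. On bar complexes, $\beta$ commutes with pullback by group homomorphisms. For more general chain maps this is true up to a controlled coboundary.

\begin{prop}\label{prop:beta}
Let $C_\bullet$, $C'_\bullet$ be based complexes and $\theta:C'_\bullet\to C_{\bullet+d}$ a map commuting with $\partial$. Assume that $\theta$ and both differentials have size $\leq D$ in the degrees involved. Then there is a number $M$, depending only on $D$, with the following properties.

(a) For a cocycle $c$ of $C_\bullet$ we have $\|\beta c\|\leq M\|c\|$.

(b) Let $c'$ be a cocycle of $C'_\bullet$ such that $\theta^*c=c'+\delta b$. Then $\theta^*\beta c=\beta c'+\delta b'$ for a cochain $b'$ with $\|b'\|\leq M(\|c\|+\|c'\|+\|b\|)$.
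\end{prop}

\pf (a) Let $x$ be a basis element and $\partial x=\sum\lambda_jy_j$. Then $\beta c(x)=\sum E(\lambda_jc(y_j))$, while $\sum\lambda_jc(y_j)=0$. So Lemma \ref{lem:E} applies.

(b) Put
\[
b'=\theta^*(Ec)-Ec'-\delta(Eb).
\]
Then $\delta b'=\theta^*\beta c-\beta c'$. For a basis element $x$ of $C'_\bullet$, expand $\theta x$ and $\partial x$ in the bases. The equality $c(\theta x)-c'(x)-b(\partial x)=0$ then reads $\sum f_j=0$. There are at most $2D+1$ terms $f_j$, each of norm at most $D(\|c\|+\|c'\|+\|b\|)$. By homogeneity $b'(x)=\sum E(f_j)$, and Lemma \ref{lem:E} applies again. \qed

\subsection{The Rudin--Shapiro complex}\label{sub:RS}

\paragraph{A. The functions.} Fix $N\geq1$. Let $\omega_1,\dots,\omega_N$ be the coordinates on the group $\{\pm1\}^N$, and let $X_N$ be its group of characters, that is, of monomials in the $\omega_h$. For a function $u$ and a character $\chi$, we write $\widehat u(\chi)$ for the mean value of $\chi u$.

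Define $P_0=Q_0=1$ and, for $1\leq h\leq N$,
\[
P_h=\frac{P_{h-1}+\omega_hQ_{h-1}}{\sqrt2},\qquad
Q_h=\frac{P_{h-1}-\omega_hQ_{h-1}}{\sqrt2}.
\]

\begin{lem}\label{lem:RS}
(a) The functions $P_h,Q_h$ take values in $\{0,\pm1,\pm\sqrt2\}$.

(b) Each of them is a sum of all the $2^h$ monomials in $\omega_1,\dots,\omega_h$, with coefficients $\pm2^{-h/2}$.

(c) We have
\[
P_h\otimes P_h+Q_h\otimes Q_h=P_{h-1}\otimes P_{h-1}+(\omega_hQ_{h-1})\otimes(\omega_hQ_{h-1}).
\]
\end{lem}

\pf By induction, each value of $(P_h,Q_h)$ is $(\pm1,\pm1)$ for even $h$, and is $(\pm\sqrt2,0)$ or $(0,\pm\sqrt2)$ for odd $h$. This gives (a). Part (b) is also an induction, since $P_{h-1}$ and $Q_{h-1}$ do not involve $\omega_h$. In (c) the cross terms cancel. \qed

\paragraph{B. The complex.} Let $T=T(N)$ be the following based complex in degrees $0$ and $1$. The basis of $T_0$ consists of the {\em vertices}
\[
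[h,\chi,R],\qquad 0\leq h\leq N,\quad \chi\in X_N,\quad R\in\{P,Q\}.
\]
The basis of $T_1$ consists of the {\em edges} $e(h,\chi)$, for $1\leq h\leq N$ and $\chi\in X_N$, with
\[
\partial e(h,\chi)=[h,\chi,P]+[h,\chi,Q]-[h-1,\chi,P]-[h-1,\chi\omega_h,Q].
\]
To the vertex $x=[h,\chi,R]$ we attach the function $u_x=\chi R_h$. Lemma \ref{lem:RS}(c) says that
\begin{equation}\label{eq:uu}
x\longmapsto u_x\otimes u_x\quad\text{is a $0$-cocycle of $T$.}
\end{equation}
Consequently $\mu(x)=\bigl(\widehat{u_x}(\psi)^2\bigr)_{\psi\in X_N}$ is a $0$-cocycle with values in $\ell^1(X_N)$. By Lemma \ref{lem:RS}(b), $\mu[h,\chi,R]$ is the uniform probability on a set of $2^h$ elements, so its entropy is $h\log2$. Therefore
\begin{equation}\label{eq:bmu}
\beta\mu(e)=\kappa\quad\text{for every edge $e$, where }\kappa=2\log2.
\end{equation}
Finally, put
\[
z_N=\frac1{N2^N}\sum_{h=1}^N\sum_{\chi\in X_N}e(h,\chi).
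\]
The sum for $\partial z_N$ telescopes, leaving only the levels $h=0$ and $h=N$. So
\begin{equation}\label{eq:z}
\|z_N\|=1,\qquad\|\partial z_N\|=4/N.
\end{equation}

\paragraph{C. Tensor powers.} Consider $T^{\otimes k}$ with the product basis. Its differential has size $\leq4k$. For $0\leq j\leq k$ define a $j$-cochain $\mu_j$ with values in $\ell^1(X_N^{k-j})$ by
\[
\mu_j(x_1\otimes\dots\otimes x_k)=\mu(x_1)\otimes\dots\otimes\mu(x_{k-j})
\]
if $x_1,\dots,x_{k-j}$ are vertices and the remaining factors are edges. On the other basis elements $\mu_j$ is zero. This is a cocycle of norm $1$. In particular, $\mu_k$ is scalar and $\mu_k(z_N^{\otimes k})=1$.

From now on, $E$ and $\beta$ are always taken with respect to the last factor of $X_N^{k-j}$.

\begin{prop}\label{prop:model}
For $j<k$ we have $\beta\mu_j=\kappa\mu_{j+1}$.
\end{prop}

\pf By homogeneity, on the support of $\mu_j$ we have
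\[
E\mu_j(x_1\otimes\dots\otimes x_k)=\mu(x_1)\otimes\dots\otimes\mu(x_{k-j-1})\cdot E\bigl(\mu(x_{k-j})\bigr).
\]
So $\delta(E\mu_j)$ can be non-zero only on a basis element having edges in the last $j$ positions and in one further position $s\leq k-j$. If $s<k-j$, the value is zero because $\mu$ is a cocycle. If $s=k-j$, it is given by \eqref{eq:bmu}. \qed

\section{Cocycles on powers of $SL_m(\CC)$}\label{sec:pow}

\subsection{Fourier coefficients of the volume}\label{sub:A}

\paragraph{A. The volume class.} Fix a non-trivial algebraic homomorphism $\iota:SL_2\to SL_m$ defined over $\QQ$. By van Est's theorem, the continuous cohomology $H^3_c(SL_m(\CC))$ is one-dimensional, with generator given by the form $\mathrm{tr}(X[Y,Z])$. Pullback by $\iota$ multiplies this form by a positive number, the Dynkin index. We use the following result of Goncharov and Bucher--Burger--Iozzi.

\begin{thm}[\cite{Go}, \cite{BBI}]
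The generator of $H^3_c(SL_m(\CC))$ is represented by a continuous bounded cocycle $v$.
\end{thm}

Fix also a closed oriented hyperbolic $3$-manifold with finite first homology, for example the Seifert--Weber space \cite{WS}. Let $\Pi\subset SL_2(\CC)$ be the preimage of its fundamental group. Then $\Pi$ has the real cohomology of the $3$-sphere. Since $\iota^*v$ represents a non-zero multiple of the hyperbolic volume, its restriction generates $H^3(\Pi)$. We omit $\iota^*$ from the notation below.

\paragraph{B. The cocycles $A_N$.} Fix $n\geq7$ and write
\[
n=3a+k,\qquad a\geq2,\quad k\in\{1,2,3\}.
\]
The letter $C$ will denote positive constants that depend on these fixed data but {\em not on $N$}. Put
\[
J_N=\{1,\dots,a\}\sqcup\bigl(\{1,\dots,k\}\times\{1,\dots,N\}\bigr),\qquad\Omega_N=\{\pm1\}^{J_N}.
\]
Denote the first $a$ coordinates on $\Omega_N$ by $\eps_1,\dots,\eps_a$. The remaining coordinates form $k$ blocks of length $N$, and the characters that involve only these blocks form the group $X_N^k$.

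For $\omega\in\Omega_N$ let $\mathrm{pr}_\omega$ be the corresponding projection of $SL_m(\CC)^{\Omega_N}$. For a character $\psi$ of $\Omega_N$ put
\[
v_\psi=\frac1{|\Omega_N|}\sum_{\omega\in\Omega_N}\psi(\omega)\,\mathrm{pr}_\omega^*v.
\]
By Parseval's identity, $\sum_\psi v_\psi(x)^2\leq\|v\|^2$ for every basis element $x$. Define a cocycle of degree $3a$ with values in $\ell^1(X_N^k)$ by
\[
c_N=\bigl(v_{\eps_1\chi}\cup v_{\eps_2\chi}\cup v_{\eps_3}\cup\dots\cup v_{\eps_a}\bigr)_{\chi\in X_N^k}.
\]
The Cauchy--Schwarz inequality gives $\|c_N\|\leq\|v\|^a$. Now put
\[
A_N=\beta^kc_N.
\]

\begin{prop}\label{prop:A}
The $A_N$ are continuous scalar $n$-cocycles with $\|A_N\|\leq C$. Each $A_N$ is the coboundary of a bounded cochain, whose norm may depend on $N$.
\end{prop}

\pf The map $E$ is continuous, and the bound follows from Proposition \ref{prop:beta}(a). A primitive is $E(\beta^{k-1}c_N)$. It is bounded because $E$ is bounded on the balls of the finite-dimensional space $\ell^1(X_N)$. \qed

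\subsection{Chains with small boundary}

\paragraph{A. Homology of powers of $\Pi$.} For a finite set $\Omega$, the algebra $H^\bullet(\Pi^\Omega)$ is the exterior algebra on the classes $\mathrm{pr}_\omega^*v$. So the homology of $\Pi^\Omega$ vanishes in degrees not divisible by $3$. We identify $H_3(\Pi^\Omega)$ with the space of functions $\RR^\Omega$, so that $\langle\mathrm{pr}_\omega^*v,f\rangle=f(\omega)$. Then $H_{3a}(\Pi^\Omega)=\Lambda^a\RR^\Omega$, with
\begin{equation}\label{eq:det}
\langle\alpha_1\cup\dots\cup\alpha_a,\ f_1\wedge\dots\wedge f_a\rangle=\det\langle\alpha_s,f_t\rangle .
\end{equation}

Given a partition of $\Omega$ into $r$ parts, the maps $\Omega\to\Pi$ that are constant on each part form a subgroup isomorphic to $\Pi^r$. Its $H_{3a}$ embeds into $\Lambda^a\RR^\Omega$ as the exterior power of the space of functions constant on each part.

\paragraph{B. Realization of the model complex.} For a degree zero basis element $x=x_1\otimes\dots\otimes x_k$ of $T^{\otimes k}$, let $u_x$ be the function $u_{x_1}\cdots u_{x_k}$ on $\Omega_N$, the $s$-th factor being evaluated on the $s$-th block of coordinates. Put
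\[
w_x=(\eps_1u_x)\wedge(\eps_2u_x)\wedge\eps_3\wedge\dots\wedge\eps_a\ \in\ H_{3a}(\Pi^{\Omega_N}).
\]
By \eqref{eq:uu}, the assignment $x\mapsto w_x$ vanishes on boundaries.

\begin{prop}\label{prop:theta}
There are maps $\theta_N:T(N)^{\otimes k}_\bullet\to C_{\bullet+3a}(\Pi^{\Omega_N})$, commuting with $\partial$, with the following properties.

(a) We have $\theta_N^*c_N=\mu_0$.

(b) There is a finite list of chains of finite powers of $\Pi$, independent of $N$, such that for every basis element $x$ the chain $\theta_N(x)$ is the image of a member of the list under an embedding $\Pi^r\to\Pi^{\Omega_N}$ given by a partition. In particular, $\theta_N$ has size $\leq C$.
\end{prop}

\pf To a basis element $x=x_1\otimes\dots\otimes x_k$ of any degree we associate a partition of $\Omega_N$. It is the partition by the values of $\eps_1,\dots,\eps_a$ and, for each $s$, of the following functions on the $s$-th block: $u_{x_s}$ if $x_s$ is a vertex, and the four functions $u_y$ with $y$ occurring in $\partial x_s$ if $x_s$ is an edge. By Lemma \ref{lem:RS}(a), there are at most $2^a5^{4k}$ parts.

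Let $\Pi_x\subset\Pi^{\Omega_N}$ be the corresponding subgroup. We number the parts in any way and so identify $\Pi_x$ with some $\Pi^r$. If $y$ occurs in $\partial x$, then $\Pi_y\subset\Pi_x$. We construct $\theta_N(x)\in C_\bullet(\Pi_x)$, and the list, by induction on the degree of $x$.

Let $x$ have degree $0$. Then $w_x\in H_{3a}(\Pi_x)$. The functions $\eps_s$ and $u_x$ take values in a fixed finite set, so only finitely many pairs $(r,w_x)$ occur as $x$ and $N$ vary. For each pair choose one representing cycle of $\Pi^r$, and use it as $\theta_N(x)$.

Let $x$ have degree $j$, with $1\leq j\leq k\leq3$. Then $\theta_N(\partial x)$ is a cycle of $\Pi_x$ of degree $3a+j-1$. It is a boundary in $C_\bullet(\Pi_x)$. For $j=1$ this holds because $y\mapsto w_y$ vanishes on $\partial x$. For $j=2,3$ it holds because $\Pi^r$ has no homology in degrees $3a+1$ and $3a+2$.

This cycle is a signed sum of at most $4k$ chains from the list built so far, each pushed forward along a homomorphism $\Pi^{r'}\to\Pi^r$ induced by a map of index sets. Hence only finitely many such cycles occur. For each of them choose one chain that it bounds, and use it as $\theta_N(x)$. This proves (b).

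For (a), note that $\langle v_\psi,f\rangle=\widehat f(\psi)$. When the $\chi$-component of $c_N$ is evaluated on $w_x$, the matrix in \eqref{eq:det} is diagonal, with entries $\widehat{u_x}(\chi),\widehat{u_x}(\chi),1,\dots,1$. Its determinant is the $\chi$-component of $\mu_0(x)$. \qed

\paragraph{C. Evaluation.} We now define the chains
\[
Z_N=\theta_N(z_N^{\otimes k})\ \in\ C_n(\Pi^{\Omega_N}).
\]

\begin{prop}\label{prop:Z}
(a) We have $\|Z_N\|\leq C$ and $\|\partial Z_N\|\leq C/N$.

(b) We have $|A_N(Z_N)-\kappa^k|\leq C/N$.

(c) Suppose that $3$ does not divide $n$. Let $F$ be a scalar $n$-cocycle of $\Pi^r$ for a fixed $r$, and let $\pi_N:\Pi^{\Omega_N}\to\Pi^r$ be any homomorphisms whose components are coordinate projections. Then $|\pi_N^*F(Z_N)|\leq C_F/N$, where $C_F$ does not depend on $N$ or $\pi_N$.
\end{prop}

\pf Part (a) follows from \eqref{eq:z} and the bound on the size of $\theta_N$.

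(b) Start with $\theta_N^*c_N=\mu_0$ and apply Propositions \ref{prop:beta} and \ref{prop:model} $k$ times. We obtain
\[
\theta_N^*A_N=\kappa^k\mu_k+\delta b_N,\qquad\|b_N\|\leq C.
\]
Now evaluate on $z_N^{\otimes k}$, whose boundary has norm at most $4k/N$.

(c) Since $H^n(\Pi^r)=0$, we have $F=\delta f$ for some cochain $f$, possibly unbounded. By Proposition \ref{prop:theta}(b), the chains $\pi_{N*}\theta_N(x)$, for basis elements $x$, range over a finite set independent of $N$ and $\pi_N$. So the cochains $\theta_N^*\pi_N^*f$ are uniformly bounded. It remains to evaluate them on $\partial(z_N^{\otimes k})$. \qed

\section{Lie groups made discrete}\label{sec:disc}

\subsection{Reminder on the transfer}

We need the transfer in a form with explicit constants.

\begin{lem}\label{lem:transfer}
Let $\Gamma$ be a lattice in a Lie group $L$, and $A$ a continuous bounded $n$-cocycle of $L$. Suppose that $A|_\Gamma=\delta b+\rho$ with $b,\rho$ bounded. Then for every chain $Z\in C_n(L)$,
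\[
|A(Z)|\leq\|\rho\|\cdot\|Z\|+\bigl(\|b\|+n\|A\|\bigr)\|\partial Z\|.
\]
\end{lem}

\pf A Borel fundamental domain gives a left $\Gamma$-equivariant Borel map $L\to\Gamma$, which we denote $g\mapsto\overline g$. Let $dx$ be the right invariant probability measure on $\Gamma\backslash L$. For a bounded cochain $f$ of $\Gamma$ put
\[
(tf)(g_0,\dots,g_j)=\int_{\Gamma\backslash L}f(\overline{xg_0},\dots,\overline{xg_j})\,dx.
\]
This is a left invariant function defined everywhere on $L^{j+1}$. The map $t$ commutes with $\delta$ and does not increase norms. Put further
\[
h(g_0,\dots,g_{n-1})=\int_{\Gamma\backslash L}\sum_{j=0}^{n-1}(-1)^j
A(xg_0,\dots,xg_j,\overline{xg_j},\dots,\overline{xg_{n-1}})\,dx.
\]
Then $\|h\|\leq n\|A\|$, and the prism identity gives $\delta h=t(A|_\Gamma)-A$. Thus $A=t\rho+\delta(tb-h)$, which implies the inequality. \qed

\subsection{Galois conjugation}

\paragraph{A. Fields and lattices.} Let $\Sb$ be one of the two $\QQ$-groups $SL_2$ and $SU_2$, where $SU_2$ is defined by the standard Hermitian form over $\QQ(i)$. For a subfield $K'\subset\RR$ we have $\Sb(K')\subset SL_2(K'(i))$. Let
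\[
K=\QQ\bigl(\sqrt[3]2,\ \sqrt q : q\text{ prime}\bigr)\ \subset\ \RR.
\]

A {\em labelling} is an injective map $p$ from $\bigcup_NJ_N$ to the set of primes. Given a labelling, put
\[
K_N^p=\QQ\bigl(\sqrt[3]2,\ \sqrt{p(j)}:j\in J_N\bigr).
\]
For each $\omega\in\Omega_N$ choose a field automorphism $\tau_\omega=\tau^p_{N,\omega}$ of $\CC$ such that
\[
\tau_\omega(i)=i,\qquad\tau_\omega(\sqrt[3]2)=e^{2\pi i/3}\sqrt[3]2,\qquad
\tau_\omega\bigl(\sqrt{p(j)}\bigr)=\omega_j\sqrt{p(j)}\quad(j\in J_N),
\]
and such that $\tau_\omega$ fixes the square roots of all other primes. This is possible because $-1$ and the primes are independent modulo squares, and $x^3-2$ stays irreducible over any multiquadratic field.

The restrictions of the $\tau_\omega$ represent each complex place of $K_N^p$ exactly once. Let $\Gamma_N^p\subset\Sb(K_N^p)$ be the group of integral points. By the theorem of Borel and Harish-Chandra \cite{BH}, it is a lattice in the product over all archimedean places,
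\[
L_N=SL_2(\CC)^{\Omega_N}\times\Sb(\RR)^{\Omega_N}.
\]
The component of this embedding in the first factor is $(\tau_\omega)_{\omega\in\Omega_N}$. We regard $A_N$ as a cocycle of $L_N$ through the first projection, and $Z_N$ as a chain of $L_N$ through the first factor.

\paragraph{B. The limit cocycle.} Let $B_N^p$ be the pullback of $A_N$ under
\[
(\tau_\omega)_{\omega\in\Omega_N}:\ SL_m(\CC)^\delta\longrightarrow SL_m(\CC)^{\Omega_N}.
\]
These cocycles are uniformly bounded. Fix a non-principal ultrafilter on the positive integers, and let $B^p$ be the pointwise limit of the $B_N^p$ along it. Then $B^p$ is an $n$-cocycle of $SL_m(\CC)^\delta$ with $\|B^p\|\leq C$. It vanishes on all cycles, because each $B_N^p$ is a coboundary.

\begin{lem}\label{lem:restr}
(a) The cocycles $B^p$ and $B^p_{N'}$, for $N'\geq N$, all pull back to the cocycle $A_N|_{\Gamma_N^p}$ of $\Gamma_N^p$.

(b) If $p'$ is a labelling whose image is disjoint from that of $p$, then $B^{p'}$ and all the $B^{p'}_{N'}$ pull back to zero on $\Gamma_N^p$.
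\end{lem}

\pf (a) For $\omega\in\Omega_{N'}$, the restriction of $\tau_\omega$ to $K_N^p(i)$ depends only on the coordinates of $\omega$ in $J_N$. So on $\Gamma^p_N$ the cocycle $v_\psi$ vanishes if $\psi$ involves any other coordinate, and otherwise equals the cocycle $v_\psi$ of level $N$. Thus $c_{N'}$ is the extension of $c_N$ by zero. Since $E$ commutes with extension by zero, the same holds after each application of $\beta$.

(b) The restriction of $\tau^{p'}_{N',\omega}$ to $K_N^p(i)$ does not depend on $\omega$. So $v_\psi$ vanishes on $\Gamma_N^p$ for all $\psi\neq1$, and $c_{N'}$ vanishes with it. \qed

\paragraph{C. Cocycles of finite type.} Let $F$ be a cocycle of finite type, that is, the pullback of a continuous bounded $n$-cocycle of $SL_m(\CC)^r$ by automorphisms $\sigma_1,\dots,\sigma_r$ of $\CC$.

\begin{lem}\label{lem:finite}
The pullback of $F$ to $\Gamma_N^p$ extends to a continuous cocycle $F_N$ of $L_N$, with $\|F_N\|$ bounded independently of $N$. If $3$ does not divide $n$, then $F_N(Z_N)\to0$ as $N\to\infty$.
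\end{lem}

\pf Each $\sigma_s$ restricts to an embedding of $K_N^p$ and so determines an archimedean place. Hence $\sigma_s|_{\Gamma_N^p}$ extends to a continuous homomorphism $L_N\to SL_2(\CC)$ which factors through that place. Pulling back along these homomorphisms defines $F_N$.

If the place is real, the homomorphism is trivial on $SL_2(\CC)^{\Omega_N}$. Suppose it is the complex place $\omega$. Then on $K_N^p(i)$ the automorphism $\sigma_s$ agrees with $\tau_\omega$, possibly composed with complex conjugation on one or both sides. On $\Sb(\RR)$, complex conjugation is either the identity or $g\mapsto{}^tg^{-1}$. So our homomorphism is $\mathrm{pr}_\omega$ followed by one of four fixed automorphisms of $SL_2(\CC)$.

It follows that the restriction of $F_N$ to $\Pi^{\Omega_N}$ has the form $\pi_N^*F'$, where $\pi_N$ is as in Proposition \ref{prop:Z}(c) and $F'$ belongs to a fixed finite set of cocycles of $\Pi^r$. That proposition gives the last statement. \qed

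\subsection{Proof of the main results}

\paragraph{A. Linear groups.} We first treat a general class of subgroups of $SL_m(\CC)$.

\begin{thm}\label{thm:main}
Let $H$ be a group, considered as discrete, with $\iota(\Sb(K))\subset H\subset SL_m(\CC)$, and let $n\geq7$. Let $p_1,p_2,\dots$ be labellings with pairwise disjoint images. For a summable real sequence $\lambda=(\lambda_j)$ put $B_\lambda=\sum_j\lambda_jB^{p_j}$.

(a) The class $[B_\lambda]\in H^n_b(H)$ maps to zero in $H^n(H)$. Its seminorm is at least $C^{-1}\sup_j|\lambda_j|$.

(b) If $3$ does not divide $n$, the same lower bound holds for the distance from $[B_\lambda]$ to the classes of finite type.

(c) The cocycle $B'=\sum_j2^{-j}B^{p_j}_{4^j}$ defines a non-zero class of seminorm zero in $H^n_b(H)$.
\end{thm}

\pf The cocycle $B_\lambda$ vanishes on cycles, so it is trivial in ordinary real cohomology.

We prove the two lower bounds together. Let $F=0$ in case (a), and let $F$ be any cocycle of finite type in case (b). Suppose that $B_\lambda-F=\delta b+\rho$ on $H$, with $b,\rho$ bounded. Fix $j$ and pull this equality back to $\Gamma_N^{p_j}$. By Lemmas \ref{lem:restr} and \ref{lem:finite}, the left side becomes the restriction of the continuous cocycle $\lambda_jA_N-F_N$ of $L_N$. Lemma \ref{lem:transfer} and Proposition \ref{prop:Z}(a) give
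\[
|\lambda_jA_N(Z_N)-F_N(Z_N)|\leq C\|\rho\|+\frac CN\bigl(\|b\|+n\|\lambda_jA_N-F_N\|\bigr).
\]
As $N\to\infty$, the left side tends to $|\lambda_j|\kappa^k$ and the last term tends to zero. Thus $|\lambda_j|\kappa^k\leq C\|\rho\|$ for every $j$, which proves (a) and (b).

(c) The series for $B'$ converges in norm, and by Proposition \ref{prop:A} each partial sum is the coboundary of a bounded cochain. So $[B']$ has seminorm zero.

Suppose that $B'=\delta b$ on $H$ with $b$ bounded. Take $N=4^j$ and pull back to $\Gamma_N^{p_j}$, where $B'$ becomes the restriction of $2^{-j}A_N$. Lemma \ref{lem:transfer} and Proposition \ref{prop:Z} give
\[
2^{-j}\bigl(\kappa^k-C4^{-j}\bigr)\leq C4^{-j}\bigl(\|b\|+1\bigr).
\]
This is false for large $j$. \qed

\begin{rem}
Take for $H$ the countable group $\iota(\Sb(K))$. A finitely generated subgroup of $H$ involves only finitely many square roots. By the proof of Lemma \ref{lem:restr}(a), the cocycle $B^p$ coincides on it with some $B^p_N$. So the class $[B^p]$ has positive seminorm, although it vanishes in the bounded cohomology of every finitely generated subgroup of $H$.
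\end{rem}

\paragraph{B. Proof of Theorems A and B.} Suppose first that $G$ is a connected non-solvable Lie subgroup of $SL_m(\CC)$. By the Levi decomposition, its Lie algebra contains a subalgebra isomorphic to $\mathfrak{sl}_2(\RR)$ or to $\mathfrak{su}_2$. Choose $\Sb$ accordingly.

The action of this subalgebra on $\CC^m$ integrates to a non-trivial algebraic representation $\iota$ of $SL_2(\CC)$. It is a sum of symmetric powers, so it is defined over $\QQ$ after a change of basis. Such a change does not affect the notion of a class of finite type. Since $\Sb(\RR)$ is connected, $G$ contains $\iota(\Sb(\RR))$. So Theorem \ref{thm:main} applies to $H=G^\delta$. The summable sequences form a space of dimension $2^{\aleph_0}$, and we obtain both theorems for $G$.

Now let $G$ be any connected non-solvable Lie group. Let $\overline G$ be the adjoint group of the quotient of $G$ by its radical. It is a non-trivial connected semisimple linear group, so Theorem A holds for it. The kernel of $G\to\overline G$ is solvable, hence amenable as a discrete group. By Gromov's theorem \cite{Gr}, a surjective homomorphism with amenable kernel induces an isometric isomorphism on real bounded cohomology. This isomorphism takes classes that are trivial in $H^n(\overline G{}^\delta)$ to classes that are trivial in $H^n(G^\delta)$. Theorem A for $G$ follows. \qed

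\end{document}
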